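# The logarithmic Kazhdan–Lusztig correspondence for all simple Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Feigin–Tipunin vertex algebra $W_p(\mathfrak g)$ is simple and $C_2$-cofinite for every simple Lie algebra $\mathfrak g$ and every $p\ge2$. We then prove that its module category is ribbon equivalent to the modular category of the corresponding small quantum group.

## 1. Introduction

### 1.1 The conjecture

Let $\mathfrak g$ be a complex simple Lie algebra of rank $\ell$ and lacing number $r$, with adjoint group $G$. Fix an integer $p\geq2$. Scale the invariant form so that short roots satisfy $(\alpha,\alpha)=2p$, and use it to identify $\mathfrak h$ with $\mathfrak h^*$. Put $p_\alpha=(\alpha,\alpha)/2$ and $\alpha^\vee=\alpha/p_\alpha$. Let $\rho$ and $\rho^\vee$ be the half-sums of the positive roots and coroots.

The root lattice $\Lambda$ is even. In the simply-laced case it is usually written $\sqrt pQ$. The *Feigin–Tipunin algebra* is the subalgebra
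$$W_p(\mathfrak g)=\bigcap_{i=1}^{\ell}\ker\oint e^{\alpha_i^\vee}(z)\,dz$$
of the lattice vertex algebra of $\Lambda$. For $\mathfrak{sl}_2$ it is the triplet algebra.

The quantum side is defined for any positive definite even lattice $\Lambda$ and any $\beta_1,\dots,\beta_n$ in the dual lattice $\Lambda^*$. Let $\widetilde{\mathcal V}$ be the category of finite-dimensional $\Lambda^*$-graded spaces, with simple objects $C_\gamma$ and braiding $e^{\pi i(\gamma,\delta)}$. *De-equivariantization by $\Lambda$* means passing to finitely generated modules over the commutative algebra $\mathcal O=\bigoplus_{\mu\in\Lambda}C_\mu$. It turns $\widetilde{\mathcal V}$ into the nondegenerate pointed category $\mathcal V$ with group $\Lambda^*/\Lambda$.

Let $\mathfrak B$ be the Nichols algebra of $\bigoplus_iC_{-\beta_i}$, and let $\mathcal U(\Lambda,\beta)$ be the category of Yetter–Drinfeld modules over $\mathfrak B$ in $\mathcal V$. Equivalently [LW], it is the centralizer of $\mathcal V^{\rm rev}$ in the Drinfeld center of the category of right $\mathfrak B$-comodules in $\mathcal V$.

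For the root lattice and $\beta_i=\alpha_i^\vee$, we write $\mathcal U_p(\mathfrak g)$. In this case the Yetter–Drinfeld modules in $\widetilde{\mathcal V}$ are the integral weight modules of the small quantum group $u_q(\mathfrak g^\vee)$ at $q=e^{\pi i/rp}$, and $\mathcal U_p(\mathfrak g)$ is their de-equivariantization. This is the modularization underlying the quasi-Hopf algebras of [CGR, GLO, Ne]. We give it the usual twist multiplied by the sign $(-1)^{(\gamma,2\rho)}$ on weight $\gamma$. On the simple module of lowest weight $\gamma$, the twist is then $e^{\pi i(\gamma,\gamma+2\rho-2\rho^\vee)}$.

The *logarithmic Kazhdan–Lusztig conjecture* [FGST, FT, CLR1, CLR2, Le] asserts that $W_p(\mathfrak g)$ is $C_2$-cofinite and that its module category is $\mathcal U_p(\mathfrak g)$.

### 1.2 Previous results

For $\mathfrak{sl}_2$, $C_2$-cofiniteness is due to Adamović and Milas [AM1]. The equivalence was proved by Creutzig, Lentner and Rupert [CLR1] for $p=2$, and by Gannon and Negron [GN] for all $p$; see also [CLR2].

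For simply-laced $\mathfrak g$, Sugimoto constructed the action of $G$ on $W_p(\mathfrak g)$. He proved the character formula and simplicity for $p\ge h^\vee-1$ [Su1, Su2]. Li and Sugimoto extended these methods to other types [LS].

Lentner [Le] gave a conditional proof of the equivalence in the simply-laced case. He assumes $C_2$-cofiniteness, rigidity, and that Frobenius–Perron dimensions are given by character asymptotics. McRae [Mc] recently proved rigidity for all simple, $\mathbb N$-graded, self-contragredient, $C_2$-cofinite vertex operator algebras. To my knowledge, the other two assumptions, and the conjecture, were open in every rank $\ell\ge2$.

### 1.3 New results

Let $\Lambda_+$ be the set of dominant elements of the root lattice, and let $L_\lambda$ be the simple $G$-module of highest weight $\lambda$. Let $\mathcal W$ be the universal principal W-algebra of $\mathfrak g$ at level $-h^\vee+1/rp$. Let $D_\lambda$ be the Drinfeld–Sokolov reduction of the Weyl module of highest weight $\lambda$ at this level. We write $\operatorname{Rep}$ for the category of grading-restricted generalized modules.

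**Theorem A.** *For every $\mathfrak g$ and every $p\ge2$, the vertex operator algebra $W_p(\mathfrak g)$ is simple, self-contragredient, of CFT type and $C_2$-cofinite. As a $G\times\mathcal W$-module it is $\bigoplus_{\lambda\in\Lambda_+}L_\lambda\otimes D_\lambda$, and each of these $D_\lambda$ is simple.*

**Theorem B.** *For every $\mathfrak g$ and every $p\geq2$, there is an equivalence of ribbon tensor categories*
$$\operatorname{Rep}W_p(\mathfrak g)\simeq\mathcal U_p(\mathfrak g).$$
*The socles of the $|\Lambda^*/\Lambda|$ simple lattice modules form a complete, irredundant list of the simple $W_p(\mathfrak g)$-modules.*

Theorem B follows from Theorem A and the next result, which needs no hypothesis on dimensions.

**Theorem C.** *Let $\Lambda$ be a positive definite even lattice. Let $\beta_1,\dots,\beta_n\in\Lambda^*$ be linearly independent, with each $e^{\beta_i}$ of conformal weight one for a conformal vector as in §2.1. Suppose that the joint kernel $W$ of their screening operators is $\mathbb N$-graded, simple, self-contragredient and $C_2$-cofinite. Then $\mathfrak B$ is finite-dimensional, and $\operatorname{Rep}W\simeq\mathcal U(\Lambda,\beta)$ as braided tensor categories.*

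The main idea for Theorem A is to evaluate a $G$-invariant two-point function at a point $x$ of the associated variety. By the definition of that variety, the result is a Laurent polynomial. A free-field computation shows that it contains a nonconstant exponential unless $x=0$.

For Theorem C we use the commutative-algebra framework of [CLR2, Le] and, as in [Le], a theorem of Angiono. A Galois argument replaces the dimension count. Theorems B and C use [Mc]; Theorem A does not.

## 2. Notation and quoted results

We write $\doteq$ for equality up to a nonzero constant.

### 2.1 Lattice algebras

Let $\Lambda$ be a positive definite even lattice, $\mathfrak h=\Lambda\otimes\mathbb C$, and $\xi\in\Lambda^*$. Let $F$ be the polynomial ring in the modes $h(-n)$, for $h\in\mathfrak h$ and $n\geq1$. It is graded by *level*, with $h(-n)$ of level $n$.

We identify each Fock module $F_\gamma=Fe^\gamma$ with $F$ as a vector space. Put $V_\gamma=\bigoplus_{\mu\in\Lambda}F_{\gamma+\mu}$ for $\gamma\in\Lambda^*$, and $V=V_0$. We use the standard conformal vector minus $\xi(-2)\mathbf 1$, so that $e^\gamma$ has weight
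$$\Delta(\gamma)=\tfrac12(\gamma,\gamma)+(\gamma,\xi).$$
The contragredient of $F_\gamma$ is $F_{-\gamma-2\xi}$. On $F_\gamma$ we have
$$Y(e^\lambda,z)\doteq z^{(\lambda,\gamma)}E^-(\lambda,z)E^+(\lambda,z).\tag{1}$$
Here $E^-(\lambda,z)$ is multiplication by $\exp\sum_{n\ge1}\lambda(-n)z^n/n$, and $E^+(\lambda,z)$ is the substitution $h(-n)\mapsto h(-n)-(\lambda,h)z^{-n}$.

If $\beta\in\Lambda^*$ and $\Delta(\beta)=1$, then $V_\beta$ has integer weights. The square-zero extension $V\oplus V_\beta$ is therefore a vertex operator algebra. The *screening operator* $S_\beta:V\to V_\beta$ is the zero mode of $e^\beta$ in this extension.

### 2.2 Rank one

Until §7, $\Lambda$ is the root lattice, $\xi=\rho-\rho^\vee$, and $W=W_p(\mathfrak g)$. Put $p_i=p_{\alpha_i}$. Then $(\xi,\alpha_i)=p_i-1$, and $\Delta(\alpha_i^\vee)=\Delta(-\alpha_i)=1$. Set
$$S_i=S_{\alpha_i^\vee},\qquad f_i=(e^{-\alpha_i})_{(0)}.$$

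Let $L^i_n$ be the modes of the component of the conformal vector in the Heisenberg algebra of $\mathbb C\alpha_i$. They form a Virasoro algebra $\mathrm{Vir}_i$ of central charge $13-6p_i-6/p_i$. The $L_0^i$-weight of $e^a$ is
$$\Delta_i(a)=\frac{(a+\xi,\alpha_i)^2-(p_i-1)^2}{4p_i}.\tag{2}$$
Let $\mathcal A_i\subset F_0$ be the subalgebra generated by this Virasoro vector and the $h(-1)\mathbf 1$ with $h\perp\alpha_i$. Its modes commute with $f_i$. Let $N^i_\gamma\subset F_\gamma$ be the $\mathcal A_i$-submodule generated by $e^\gamma$.

We use the following standard facts on Virasoro Fock modules [FF, AM1, NT]. Put $\varphi(y)=\prod_{k\ge1}(1-y^k)$.

**(R1)** Let $\gamma\in\Lambda^*$ satisfy $(\gamma,\alpha_i)=p_in-s$, with $n\ge0$ and $0\le s<p_i$. Then $N^i_\gamma=\ker(f_i^{n+1}|_{F_\gamma})$, and $f_i^n$ is injective on $N^i_\gamma$. As a $\mathrm{Vir}_i$-module, $N^i_\gamma$ is a sum of copies of the simple module of lowest weight $\Delta_i(\gamma)$. Its generating function by level is $(1-y^{(n+1)(s+1)})/\varphi(y)^\ell$.

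**(R2)** For $\mu\in\Lambda$, we have $F_\mu\cap\ker S_i=\bigoplus_k f_i^kN^i_{\mu+k\alpha_i}$, where $k\ge\max(0,-(\mu,\alpha_i^\vee))$.

### 2.3 Principal W-algebras

For $t>0$, let $\mathcal W(t)$ and $D_\lambda(t)$ be the W-algebra and the reduced Weyl module at level $-h^\vee+1/(rpt^2)$. Define $\mathcal A_i(t)$ as above, with $\xi$ replaced by $t\rho-t^{-1}\rho^\vee$. The *symbol* of an element of $F$ is its part of highest polynomial degree. Let $\Sigma$ be the Weyl group.

**(D1)** [Ar, AF] The Miura map embeds $\mathcal W(t)$ in $F_0$, inside the kernels of the zero modes of the $e^{-t\alpha_i}$. The image is freely generated by $\ell$ vectors whose symbols are basic $\Sigma$-invariants in the variables $h(-1)$.

**(D2)** [AF, §§2–4] If $t^2$ is irrational, then $\mathcal W(t)\subset\mathcal A_i(t)$, and $D_\lambda(t)$ is isomorphic to the $\mathcal W(t)$-submodule of $F_{t\lambda}$ generated by $e^{t\lambda}$. By the rank-one case, $\mathcal A_i(t)e^{t\lambda}$ has generating function $(1-y^{(\lambda,\alpha_i^\vee)+1})/\varphi(y)^\ell$.

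**(D3)** For all $t$, the module $D_\lambda(t)$ is $C_1$-cofinite [CDN, Prop. 4.1] and has generating function $\prod_{\alpha>0}(1-y^{(\lambda+\rho,\alpha^\vee)})/\varphi(y)^\ell$ [AF]. The zero modes of $\mathcal W(t)$ act on its lowest weight line as they do on $e^{t\lambda}$. This last statement follows from (D2) by continuity in $t$.

## 3. The action of $G$

The following result is due to [Su1, LS]. We include a short proof that is uniform in $\mathfrak g$ and $p$.

**Proposition 3.1.** *The group $G$ acts on $W$ by automorphisms, with weight spaces $W\cap F_\mu$ and lowering operators $f_i$. We have*
$$W\cong\bigoplus_{\lambda\in\Lambda_+}L_\lambda\otimes T_\lambda,\qquad T_\lambda=\bigcap_iN^i_\lambda\ni e^\lambda,$$
*where $T_\lambda$ is the space of highest weight vectors of weight $\lambda$. Moreover $W$ is of CFT type and $W_1=0$.*

*Proof.* By (1), $f_ie^{\alpha_j^\vee}$ vanishes for $i\neq j$, and is a multiple of $L_{-1}e^{\alpha_i^\vee-\alpha_i}$ for $i=j$. Hence $f_iS_j=S_jf_i$, and $f_i$ preserves $W$. By (R1) and (R2), $f_i$ extends to a locally finite $\mathfrak{sl}_2$-action $(e_i,h_i,f_i)$ on $\ker S_i$. Here $h_i=(\mu,\alpha_i^\vee)$ on $F_\mu$, and the highest weight spaces are the $N_\mu^i$ with $(\mu,\alpha_i^\vee)\geq0$.

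We show that $e_i$ preserves $W$. Write $v\in W\cap F_\mu$ as $\sum_kf_i^kv_k$ according to (R2), and put $n_k=(\mu,\alpha_i^\vee)+2k\ge k$. Fix $j\ne i$ and put $\gamma_k=\mu+k\alpha_i+\alpha_j^\vee$. Then $(\gamma_k,\alpha_i)=p_in_k-s$, where $s=-(\alpha_j^\vee,\alpha_i)$ lies in $[0,p_i-1]$ because $p\ge2$.

Since $f_i^{n_k+1}S_jv_k=0$, (R1) gives $S_jv_k\in N^i_{\gamma_k}$. The terms of $0=S_jv=\sum_kf_i^kS_jv_k$ therefore lie in distinct $\mathrm{Vir}_i$-isotypic components. As $f_i^k$ is injective on $N^i_{\gamma_k}$, each $S_jv_k$ vanishes. So every $v_k$ lies in $W$, and $e_iv\in W$.

For $j\ne i$ put $n=-(\alpha_j,\alpha_i^\vee)$. By (R1), $f_i^{n+1}e^{-\alpha_j}=0$, so $(\operatorname{ad}f_i)^{n+1}f_j=0$. In each finite-dimensional $\mathfrak{sl}_2$-module $\operatorname{End}(W_m)$, the vector $f_j$ has weight $n$. It is thus a highest weight vector, that is, $[e_i,f_j]=0$. The Serre relations are automatic in finite dimension, so $G$ acts on each $W_m$.

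The products $W_a\otimes W_b\to W_c$ and the conformal vector are invariant under $\mathfrak h$ and the $f_i$. Hence they are $G$-invariant.

Finally, $\Delta(\lambda)\ge2$ for $0\neq\lambda\in\Lambda_+$, and the weight-one part of $T_0$ is $\bigcap_i\alpha_i^\perp=0$. ∎

## 4. A product formula and simplicity

For $u\in F_\gamma$, define two polynomial functions on $\mathfrak h$:

- $u[a]$ is obtained by substituting $h(-n)\mapsto-(a,h)$ for all $n$.
- $\bar u(x)$ is obtained by substituting $h(-1)\mapsto(x,h)$, and $h(-n)\mapsto0$ for $n\ge2$.

Thus $u[a]$ is the coefficient of $e^{a+\gamma}$ when the Heisenberg vertex operator of $e^a$ at $z=1$ is applied to $u$. If $u$ has level $d$, then $u[a]$ has degree at most $d$, and its part of degree $d$ is $(-1)^d\bar u(a)$.

For $\mu\in\Lambda$ with dominant conjugate $\mu_+$, let $u_\mu\in F_\mu$ be an extremal vector of weight $\mu$ in $U(\mathfrak g)e^{\mu_+}\cong L_{\mu_+}$.

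**Proposition 4.1.** *We have*
$$u_\mu[a]\doteq\prod_{\alpha>0}\ \prod_{\substack{0<k<-(\mu,\alpha)\\ p_\alpha\nmid k}}\big((a+\xi,\alpha)-k\big).$$

*Proof.* For dominant $\mu$, both sides are nonzero constants. It suffices to pass from $\mu$ to $s_i\mu$ when $n=(\mu,\alpha_i^\vee)>0$. In that case $u_\mu\in N^i_\mu$ and $u_{s_i\mu}\doteq f_i^nu_\mu$.

Let $v\in F_\gamma$ have $L^i_0$-weight $d$. For $k\ge1$ and $h\perp\alpha_i$, the Ward identities give
$$(L^i_{-k}v)[a]=\big(d+k\Delta_i(a)-\Delta_i(a+\gamma)\big)v[a],\qquad(h(-k)v)[a]=-(a,h)v[a].$$
Put $a'=s_i(a+\xi)-\xi$. Then $(a',h)=(a,h)$, and (2) gives
$$\Delta_i(a')=\Delta_i(a),\qquad\Delta_i(a'+\mu)=\Delta_i(a+s_i\mu).$$
Also $f_i^ne^\mu$ and $e^\mu$ have the same $L_0^i$-weight. Write $u_\mu$ as a polynomial in the $L^i_{-k}$ and $h(-k)$ applied to $e^\mu$. Commuting $f_i^n$ through this polynomial, we obtain
$$(f_i^nu_\mu)[a]=u_\mu[a']\cdot(f_i^ne^\mu)[a].\tag{3}$$

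Put $b=-(a,\alpha_i)$, and let $\operatorname{CT}$ denote the constant term. By (1),
$$(f_i^ne^\mu)[a]\doteq\operatorname{Res}_{t_1,\dots,t_n}\prod_{j<k}(t_j-t_k)^{2p_i}\prod_jt_j^{-np_i}(1-t_j)^b\doteq\operatorname{CT}\prod_jt_j^{1-p_i}(1-t_j)^b\prod_{j\ne k}\Big(1-\frac{t_j}{t_k}\Big)^{p_i}.$$
The Morris identity (see [FW]) states that, for integers $A,B,m\geq0$,
$$\operatorname{CT}\prod_{j=1}^n(1-t_j)^A(1-t_j^{-1})^B\prod_{j\ne k}\Big(1-\frac{t_j}{t_k}\Big)^{m}=\prod_{j=0}^{n-1}\frac{(A+B+jm)!\,((j+1)m)!}{(A+jm)!\,(B+jm)!\,m!}.$$
Take $m=p_i$, $B=p_i-1$ and $A=b-p_i+1$. For large integers $b$, and hence as polynomials in $b$, we get
$$(f_i^ne^\mu)[a]\doteq\prod_{j=0}^{n-1}\prod_{l=0}^{p_i-2}(b+jp_i-l)\doteq\prod_{\substack{0<k<np_i\\p_i\nmid k}}\big((a+\xi,\alpha_i)-k\big).$$
This is the factor for $\alpha_i$ in the claimed formula for $s_i\mu$. Since $s_i$ permutes the other positive roots, the term $u_\mu[a']$ in (3) supplies the remaining factors. ∎

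**Corollary 4.2.** *For $\lambda\in\Lambda_+$,*
$$u_{-\lambda}[\lambda]\neq0,\qquad\bar u_{-\lambda}(x)\doteq\prod_{\alpha>0}(x,\alpha)^{(p_\alpha-1)(\lambda,\alpha^\vee)}.$$

*Proof.* At $a=\lambda$ every factor in Proposition 4.1 is positive, because $(\xi,\alpha)>0$. The product has degree $\sum_{\alpha>0}(\lambda,\alpha-\alpha^\vee)=2(\lambda,\xi)$. This equals the level $\Delta(-w_0\lambda)-\Delta(-\lambda)$ of $u_{-\lambda}$, where $w_0\in\Sigma$ is the longest element. So its leading part is $\pm\bar u_{-\lambda}$. ∎

**Proposition 4.3.** *$W$ is simple and self-contragredient.*

*Proof.* Since $W_0=\mathbb C\mathbf 1$ and $W_1=0$, there is a unique invariant bilinear form with $\langle\mathbf 1,\mathbf 1\rangle=1$ [Li1]. It is $G$-invariant by uniqueness. Its radical $I$ is the maximal proper ideal of $W$, and is $G$-stable.

Suppose $I\ne0$. Choose a nonzero homogeneous $u\in I\cap F_\mu$ whose level is minimal as $\mu$ varies. For $\lambda\in\Lambda_+$, write $E^+(\lambda,z)u=\sum_{j=0}^ku^{(j)}z^{-j}$ with $u^{(k)}\neq0$. By (1), the lowest coefficient of $Y(e^\lambda,z)u$ is a nonzero multiple of $u^{(k)}\in F_{\mu+\lambda}$. Minimality forces $k=0$.

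Thus $E^+(\lambda,z)u=u$. Taking the logarithm gives $\lambda(n)u=0$ for all $n>0$. Since $\Lambda_+$ spans $\mathfrak h$, we have $u\doteq e^\mu$. Applying (1) again, $I$ contains $e^{\mu+\nu}$ for all $\nu\in\Lambda_+$. In particular it contains $e^\lambda$ for some $\lambda\in\Lambda_+$.

One coefficient of $Y(e^\lambda,z)u_{-\lambda}$ is a nonzero multiple of $u_{-\lambda}[\lambda]\mathbf 1$. By Corollary 4.2, $\mathbf 1\in I$, a contradiction. ∎

## 5. The multiplicity spaces

**Proposition 5.1.** *We have $T_0=\mathcal W$. For each $\lambda\in\Lambda_+$, the $\mathcal W$-module $T_\lambda$ is simple and isomorphic to $D_\lambda$. In particular it is $C_1$-cofinite.*

*Proof.* By (D1) and (R1), $\mathcal W\subset T_0=\bigcap_i\mathcal A_i$. For the converse we use a codimension-two argument, familiar from the theory of the Feigin–Frenkel center.

Regard $F$ as the ring of functions on the jet scheme $J_\infty\mathfrak h$. The symbols of the PBW monomials of $\mathcal A_i$ are linearly independent. So the symbols of elements of $\mathcal A_i$ span $\mathbb C[J_\infty(\mathfrak h/s_i)]$. Likewise, those of $\mathcal W$ span $\mathbb C[J_\infty(\mathfrak h/\Sigma)]$. By induction on polynomial degree, it suffices to prove, for every $n$, that
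$$\bigcap_i\mathbb C[J_n(\mathfrak h/s_i)]=\mathbb C[J_n(\mathfrak h/\Sigma)].$$

An element $\psi$ of the left side is $\Sigma$-invariant. So it lies in $\mathbb C[J_n(\mathfrak h/s_\alpha)]$ for every root $\alpha$, and it descends to $J_n(\mathfrak h_{\rm reg}/\Sigma)$. Let $\mathfrak h_\alpha$ be the open set of points whose stabilizer is contained in $\{1,s_\alpha\}$. The maps $\mathfrak h_\alpha/s_\alpha\to\mathfrak h/\Sigma$ are étale. They cover an open set $U$ whose complement has codimension at least two.

Jet schemes commute with étale base change, so $\psi$ is regular on $J_nU$. The complement of $J_nU$ in the affine space $J_n(\mathfrak h/\Sigma)$ has codimension at least two, so $\psi$ is regular everywhere. This proves $T_0=\mathcal W$.

For a compact group acting continuously on a simple vertex operator algebra, the multiplicity spaces are simple modules over the invariants [DLM]. Applied to the compact form of $G$, this shows that $T_\lambda$ is a simple $\mathcal W$-module. Its lowest weight line is $\mathbb Ce^\lambda$. By (D3), it is therefore the simple quotient of the submodule of $D_\lambda$ generated by the lowest weight line.

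It remains to show that $\dim(T_\lambda)_d\ge\dim(D_\lambda)_d$ at each level $d$. Let $t\to1$ with $t^2$ irrational, identifying all Fock spaces with $F$. The space $(\mathcal A_i(t)e^{t\lambda})_d$ is spanned by vectors depending continuously on $t$. By (D2) and (R1) it has the same dimension as $(N^i_\lambda)_d$, so it converges to that space in the Grassmannian.

Every limit point of the spaces $(\mathcal W(t)e^{t\lambda})_d$ therefore lies in $\bigcap_i(N^i_\lambda)_d=(T_\lambda)_d$. By (D2) and (D3), these spaces have dimension $\dim(D_\lambda)_d$. ∎

## 6. $C_2$-cofiniteness

Let $C_2(W)$ be the span of the vectors $a_{(-n)}b$ with $n\ge2$, and let $R_W=W/C_2(W)$ be Zhu's commutative algebra. By (D1), the map $u\mapsto\bar u$ identifies $R_{\mathcal W}$ with $\mathbb C[\mathfrak h]^\Sigma$.

**Lemma 6.1.** *If $\lambda\in\Lambda_+$, $\mu\in\Lambda$ and $(\lambda,\mu)>2\Delta(\lambda)$, then $W\cap F_\mu\subset C_2(W)$.*

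*Proof.* Dualizing $W\subset V$ and using Proposition 4.3 gives a surjection of $W$-modules $V_{-2\xi}\to W$. It maps $F_{\mu-2\xi}$ onto $W\cap F_\mu$. It therefore suffices to show that $F_{\mu-2\xi}$ is spanned by vectors $(e^\lambda)_{(-n)}v$ with $n\ge2$ and $v\in F_{\mu-2\xi-\lambda}$.

Fix a level $d$, and put $m=(\lambda,\mu-2\xi-\lambda)\ge1$. If $v$ has level $j\le d$, then the level-$d$ component of $Y(e^\lambda,z)v$ is its coefficient of $z^{m+d-j}$. The exponent is positive, so this component has the required form.

The operator $E^+(\lambda,1)$ is invertible on $F_{\le d}$, and $E^-(\lambda,1)$ is invertible on $F/F_{>d}$. Hence these components span the whole level-$d$ subspace. ∎

**Corollary 6.2.** *$R_W$ is a finitely generated $R_{\mathcal W}$-module.*

*Proof.* Apply Lemma 6.1 with $\lambda=2\rho$. Only finitely many $\mu\in\Lambda_+$ fail its hypothesis. As $C_2(W)$ is $G$-stable, it contains all but finitely many summands $L_\mu\otimes T_\mu$.

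Each remaining summand is $C_1$-cofinite over $\mathcal W$ by Proposition 5.1. By induction on conformal weight, its image in $R_W$ is generated by the image of a graded complement of its $C_1$-subspace. ∎

**Proposition 6.3.** *The kernel $J$ of $\mathbb C[\mathfrak h]^\Sigma=R_{\mathcal W}\to R_W$ has no common zero $x\ne0$ in $\mathfrak h$.*

*Proof.* The zero set is stable under $\mathbb C^\times$ and $\Sigma$. If it contains some $x\neq0$, we may assume that $\operatorname{Re}x$ is nonzero and dominant. Choose $i$ with $\operatorname{Re}(x,\alpha_i)>0$. Let $\lambda\in\Lambda_+$ be a positive multiple of the $i$-th fundamental weight.

Every weight $\nu\ne\lambda$ of $L_\lambda$ satisfies $\nu\le\lambda-\alpha_i$. Hence
$$\operatorname{Re}(x,\lambda)>\operatorname{Re}(x,\nu),\qquad\operatorname{Re}(x,\lambda)>0.\tag{4}$$
Every positive root $\alpha$ with $(\lambda,\alpha)\neq0$ involves $\alpha_i$, and so has $(x,\alpha)\ne0$. Corollary 4.2 gives
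$$\bar u_{-\lambda}(x)\ne0.\tag{5}$$

The $\mathfrak g$-modules generated by $e^\lambda$ and $u_{-\lambda}$ are dual to each other. Choose dual weight bases $\{v_j\}$ and $\{v^j\}$ with $v_1=e^\lambda$ and $v^1=u_{-\lambda}$. Put
$$\Omega(z)=\sum_jY(v_j,z)v^j.$$
Its coefficients lie in $W^G=\mathcal W$. The coefficients of positive powers of $z$ lie in $C_2(W)$, so they define elements of $J$. Writing $\chi(u)=\bar u(x)$, we conclude that $\chi(\Omega(z))$ is a Laurent polynomial.

We now compute it using free fields. Let $v\in F_\nu$ and $v'\in F_{-\nu}$. The field $Y(v,z)$ is a finite sum of normally ordered products of $Y(e^\nu,z)$ with derivatives of Heisenberg fields. The annihilation parts, applied to $v'$, give Laurent polynomials in $z$.

The map $\chi:F\to\mathbb C$ is a ring homomorphism. It sends the creation part of $h(z)$ to the constant $(x,h)$, and it sends $E^-(\nu,z)$ to $e^{(x,\nu)z}$. Therefore
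$$\chi(\Omega(z))=\sum_\nu Q_\nu(z)e^{(x,\nu)z},\qquad Q_\nu\in\mathbb C[z,z^{-1}],$$
where $\nu$ runs over the weights of $L_\lambda$. By (1),
$$Q_\lambda(z)\doteq z^{-(\lambda,\lambda)}\chi\big(E^+(\lambda,z)u_{-\lambda}\big)=z^{-(\lambda,\lambda)}\big(\bar u_{-\lambda}(x)+O(z^{-1})\big).$$
This is nonzero by (5). By (4), the exponent $(x,\lambda)$ differs from $0$ and from all the other exponents. Distinct exponentials are linearly independent over $\mathbb C(z)$, so $\chi(\Omega(z))$ is not a Laurent polynomial. This is a contradiction. ∎

**Proof of Theorem A.** By Proposition 6.3 and the Nullstellensatz, $R_{\mathcal W}/J$ is finite-dimensional. By Corollary 6.2, so is $R_W$. The other assertions are Propositions 3.1, 4.3 and 5.1. ∎

## 7. The tensor category

We now assume the hypotheses of Theorem C. Tensor subcategories are always full and closed under subquotients. We use three known results.

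**(T1)** [Hu; Mc, Thm. 1.3] The category $\mathcal C=\operatorname{Rep}W$ is a finite ribbon tensor category with nondegenerate braiding $c$.

**(T2)** [CKM] The lattice algebra $V$ is a commutative algebra in $\mathcal C$. An object of its module category $\mathcal B=\mathcal C_V$ is a $W$-module $X$ with a unital, associative $W$-intertwining operator of type $\binom X{V\,X}$. The double braiding acts on this operator by monodromy. The local modules form the braided category $\operatorname{Rep}V\simeq\mathcal V$.

**(T3)** [CSZ, SY1] Since the algebra $V$ is simple and $\mathcal C$ is nondegenerate, $\mathcal B$ is a finite tensor category, and
$$\operatorname{FPdim}\mathcal B=\operatorname{FPdim}_{\mathcal C}(V)\operatorname{FPdim}\mathcal V,\qquad\mathcal Z(\mathcal B)\simeq\mathcal C\boxtimes\mathcal V^{\rm rev}.$$
Here $N\in\mathcal C$ corresponds to the free module $\Phi(N)=N\otimes V$, with half-braiding induced by $c_{N,X}$. An object $C\in\mathcal V$ has half-braiding induced by $c_{X,C}^{-1}$.

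In particular, $\mathcal C$ is the centralizer of $\mathcal V^{\rm rev}$ in $\mathcal Z(\mathcal B)$. It suffices to identify $\mathcal B$ together with the maps $c_{X,C}$.

### 7.1 Generators of $\mathcal B$

We first attach an object of $\mathcal B$ to each screening, using Li's deformation [Li2, AM2], as proposed in [Le]. In the vertex operator algebra $M_i=V\oplus V_{\beta_i}$, put
$$\mathsf D(z)=\operatorname{Res}_w\log(z+w)\,Y(e^{\beta_i},w),$$
expanding in nonnegative powers of $w$. For $a\in V$, the vector $\mathsf D(z)a$ is $(S_{\beta_i}a)\log z$ plus a polynomial in $z^{-1}$. Define
$$Y_i(a,z)=Y\big(a+\mathsf D(z)a,z\big).$$

The commutator formula and the vanishing of products in $V_{\beta_i}$ give
$$(1+\mathsf D(z))Y(a,w)=Y\big((1+\mathsf D(z+w))a,w\big)(1+\mathsf D(z)).$$
Also $[L_{-1},\mathsf D(z)]=-\mathsf D'(z)$. So $Y_i$ inherits from $Y$ the unit, derivative, commutativity and associativity properties, with chosen branches of the logarithms.

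No logarithm occurs for $a\in W$, and the new $L_0$ is $L_0+S_{\beta_i}$. Thus $Y_i$ makes $M_i$ a grading-restricted generalized $W$-module and an object of $\mathcal B$. There is an exact sequence
$$0\to V_{\beta_i}\to M_i\to V\to0.\tag{6}$$

The field $Y_i(a,z)$ has trivial monodromy if and only if $S_{\beta_i}a=0$. Since $S_{\beta_i}\ne0$, the object $M_i$ is not local, and (6) does not split.

**Proposition 7.1.** *The tensor category $\mathcal B$ is generated by $\mathcal V$ and the $M_i$.*

The argument is an instance of the Galois correspondence between subalgebras and tensor subcategories; compare [SY2].

*Proof.* For a tensor subcategory $\mathcal D\subset\mathcal B$, let $\mathcal Z(\mathcal D;\mathcal B)$ be the category of objects of $\mathcal B$ with a half-braiding against $\mathcal D$. It is the dual of $\mathcal D\boxtimes\mathcal B^{\rm op}$ with respect to $\mathcal B$. So it has dimension $\operatorname{FPdim}\mathcal D\cdot\operatorname{FPdim}\mathcal B$, and the forgetful functor $\mathcal Z(\mathcal B)\to\mathcal Z(\mathcal D;\mathcal B)$ is surjective [EGNO, §§7.16–7.17; Sh, §4].

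Let $I_{\mathcal D}\in\mathcal Z(\mathcal B)$ be the value of the right adjoint on the unit. By [EGNO, Lemma 6.2.4],
$$\operatorname{FPdim}I_{\mathcal D}=\operatorname{FPdim}\mathcal B/\operatorname{FPdim}\mathcal D.\tag{7}$$

Morphisms $Z\to I_{\mathcal D}$ are the morphisms $Z\to\mathbf 1$ in $\mathcal B$ that respect the half-braidings against $\mathcal D$. Take $Z=\Phi(N)$. These are then the maps $N\to V$ in $\mathcal C$ for which the induced action of $N$ on every $X\in\mathcal D$ is invariant under the double braiding.

For $\mathcal D=\mathcal V$ this condition always holds. We obtain a map $\Phi(V)\to I_{\mathcal V}$ that induces a bijection on $\operatorname{Hom}(\Phi(N),-)$ for all $N$. By (T3), $\Phi(\mathcal C)$ is closed under subobjects in $\mathcal Z(\mathcal B)$, so this map is injective. By (7) and (T3), it is an isomorphism.

Now let $\mathcal D$ be generated by $\mathcal V$ and the $M_i$. By Yoneda's lemma, $I_{\mathcal D}\subset I_{\mathcal V}$. So $I_{\mathcal D}=\Phi(N)$ for a $W$-submodule $N\subset V$ that acts without monodromy on every $M_i$. This forces $N\subset\bigcap_i\ker S_{\beta_i}=W$.

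By (7), $\operatorname{FPdim}\mathcal D=\operatorname{FPdim}\mathcal B$. Hence $\mathcal D=\mathcal B$ [EGNO, Prop. 6.3.3]. ∎

### 7.2 Graded objects and a fiber functor

Let $\widetilde{\mathcal B}$ consist of the objects of $\mathcal B$ with a $\Lambda$-grading for which $F_\mu\subset V$ acts with degree $\mu$. Morphisms preserve degree.

These are the equivariant objects for the torus $\operatorname{Hom}(\Lambda,\mathbb C^\times)$ on which the torus acts algebraically. Equivariant objects form a rigid monoidal category. Algebraicity passes to tensor products, which are spanned by coefficients of equivariant intertwining operators. It also passes to duals, because the dual of $X$ embeds in $V\otimes X'$, where $X'$ is the contragredient. So $\widetilde{\mathcal B}$ is a locally finite tensor category.

Let $C_\gamma$ be $V_\gamma$ with $F_{\gamma+\mu}$ in degree $\mu$. The local objects of $\widetilde{\mathcal B}$ are the finite sums of the $C_\gamma$. We have $C_\gamma\otimes C_\delta\cong C_{\gamma+\delta}$, and $C_\gamma$ has self-braiding $e^{\pi i(\gamma,\gamma)}$. Semisimple pointed braided categories are classified by their quadratic forms, so these objects form $\widetilde{\mathcal V}$.

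The sequence (6) lifts to $0\to C_{\beta_i}\to M_i\to C_0\to0$. Decomposing maps into homogeneous components gives, for graded $X_1,X_2$,
$$\operatorname{Hom}_{\mathcal B}(X_1,X_2)=\bigoplus_{\mu\in\Lambda}\operatorname{Hom}_{\widetilde{\mathcal B}}(C_\mu\otimes X_1,X_2).\tag{8}$$

Call a *word* any finite direct sum of tensor products of the $C_\gamma$, the $M_i$ and their iterated duals. By Proposition 7.1, a projective object of $\mathcal B$ is a subquotient of a word. It is also injective, so it is a direct summand of that word. Hence every object of $\mathcal B$ is a quotient of a word. By (8), the same holds in $\widetilde{\mathcal B}$.

Choose a homomorphism $\operatorname{ht}:\Lambda^*\to\mathbb R$ with $\operatorname{ht}\beta_i=1$ for all $i$. Consider objects with a finite decreasing filtration $X^{\ge t}$ such that $X^{\geq t}/X^{>t}$ is a sum of objects $C_\gamma$ with $\operatorname{ht}\gamma=t$. The $C_\gamma$ and $M_i$ have such filtrations. The property passes to sums, tensor products, duals and subquotients. So every object of $\widetilde{\mathcal B}$ has one.

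The filtration is unique and functorial, because $X^{\ge t}$ is the largest subobject whose composition factors all have height at least $t$. By uniqueness, it agrees with the induced filtration on subobjects, quotients and tensor products. Therefore
$$\operatorname{gr}:\widetilde{\mathcal B}\to\widetilde{\mathcal V}$$
is an exact faithful tensor functor that restricts to the identity on $\widetilde{\mathcal V}$. Naturality of the braiding gives
$$\operatorname{gr}(c_{X,C})=c_{\operatorname{gr}X,C}\qquad(C\in\widetilde{\mathcal V}).\tag{9}$$

### 7.3 Identification of the Hopf algebra

Compose $\operatorname{gr}$ with the forgetful functor to vector spaces. Tannaka reconstruction identifies $\widetilde{\mathcal B}$ with the finite-dimensional right comodules over a Hopf algebra $K$. There are Hopf maps $\mathbb C[\Lambda^*]\to K\to\mathbb C[\Lambda^*]$ whose composite is the identity. Write $g_\gamma$ for the group-like element of $C_\gamma$.

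The comodule $M_i$ has a basis $m_0,m_1$ of degrees $0,\beta_i$, with coaction
$$m_1\mapsto m_1\otimes g_{\beta_i},\qquad m_0\mapsto m_0\otimes1+m_1\otimes g_{\beta_i}x_i.$$
The element $x_i$ is nonzero because (6) does not split. It maps to zero in $\mathbb C[\Lambda^*]$, and its coproduct is $x_i\otimes g_{-\beta_i}+1\otimes x_i$. By (9), the colinearity of $c_{M_i,C_\gamma}$ says that
$$g_\gamma^{-1}x_ig_\gamma=e^{-\pi i(\beta_i,\gamma)}x_i.\tag{10}$$

The subalgebra generated by the $g_\gamma$ and $x_i$ is stable under the antipode and its inverse. So it contains the matrix coefficients of all words, and equals $K$.

By Radford's theorem, $K=\mathbb C[\Lambda^*]\#H$, where $H$ is the algebra of left coinvariants. It is generated by the primitive elements $x_i$, of degrees $-\beta_i$. By (10), $H$ is a Hopf algebra in $\widetilde{\mathcal V}$. Thus $\widetilde{\mathcal B}$ is the category of right $H$-comodules in $\widetilde{\mathcal V}$.

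The algebra $H$ is finite-dimensional. Indeed, it is a right $K$-subcomodule of $K$ with socle $\mathbb C1$. By (8), each of its nonzero finite-dimensional subcomodules has socle $\mathbf 1$ in $\mathcal B$ as well. Its length is therefore bounded by that of the injective hull of $\mathbf 1$ in the finite category $\mathcal B$.

Since the $\beta_i$ are linearly independent, $H$ is a connected $\mathbb N$-graded Hopf algebra generated in degree one. Its braiding is diagonal and factors through a finite quotient of $\Lambda^*$. Angiono's theorem [An, §4] states that a finite-dimensional Hopf algebra with these properties is the Nichols algebra of its degree-one part. So $H=\mathfrak B$.

### 7.4 Conclusion

**Proof of Theorem C.** We have identified $\widetilde{\mathcal B}$ with the $\mathfrak B$-comodules in $\widetilde{\mathcal V}$. The identification is the identity on $\widetilde{\mathcal V}$, and it respects the maps $c_{X,C}$ by (9). It remains to remove the grading.

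For $X\in\mathcal B$, grade $X\otimes\mathbb C[\Lambda]$ by the second factor. Let $a\in F_\mu$ act by its vertex operator on $X$ and by translation by $\mu$ on $\mathbb C[\Lambda]$. Translations make this an $\mathcal O$-module. Since $X$ is a quotient of a word, it is a finitely generated $\mathcal O$-module in the ind-completion of $\widetilde{\mathcal B}$.

Taking coinvariants for the translations is an inverse to this construction, and is monoidal. So $\mathcal B$ is the de-equivariantization of $\widetilde{\mathcal B}$, compatibly with $\mathcal V$ and the maps $c_{X,C}$.

Hence $\mathcal B$ is the category of $\mathfrak B$-comodules in $\mathcal V$, with its standard embedding $\mathcal V^{\rm rev}\to\mathcal Z(\mathcal B)$. By (T3), $\mathcal C$ is the centralizer of this embedding, which is $\mathcal U(\Lambda,\beta)$. ∎

**Proof of Theorem B.** Theorems A and C give a braided equivalence. Under it, $\Phi:\mathcal C\to\mathcal B$ becomes the forgetful functor from Yetter–Drinfeld modules to comodules.

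By the triangular decomposition, the simple weight modules of the small quantum group are classified by their lowest weights $\gamma\in\Lambda^*$. As a $\mathfrak B$-comodule, the one of lowest weight $\gamma$ has top $C_\gamma$. The lattice $\Lambda$ acts freely on these labels. So the simple objects $X_\gamma$ of $\mathcal C$ are indexed by $\Lambda^*/\Lambda$, and
$$\operatorname{Hom}_{\mathcal C}(X_\delta,V_\gamma)=\operatorname{Hom}_{\mathcal B}(\Phi X_\delta,V_\gamma)$$
is one-dimensional if $\delta\equiv\gamma\pmod\Lambda$, and zero otherwise. Thus $X_\gamma$ is the socle of $V_\gamma$.

The twist $e^{2\pi iL_0}$ acts on $X_\gamma$ by $e^{2\pi i\Delta(\gamma)}$, which is the value specified in §1.1. Two ribbon structures differ by a natural automorphism of the identity functor whose square is $1$. If they agree on simple objects, this automorphism is also unipotent, hence trivial. So the equivalence is ribbon. ∎

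## References

- [AM1] D. Adamović, A. Milas, *On the triplet vertex algebra W(p)*, Adv. Math. 217 (2008).
- [AM2] D. Adamović, A. Milas, *Lattice construction of logarithmic modules for certain vertex algebras*, Selecta Math. 15 (2009).
- [An] I. Angiono, *On Nichols algebras of diagonal type*, J. reine angew. Math. 683 (2013).
- [Ar] T. Arakawa, *Introduction to W-algebras and their representation theory*, in Perspectives in Lie Theory, Springer, 2017.
- [AF] T. Arakawa, E. Frenkel, *Quantum Langlands duality of representations of W-algebras*, Compos. Math. 155 (2019).
- [CSZ] K. Coulembier, M. Stroiński, T. Zorman, *Simple algebras and exact module categories*, 2025.
- [CDN] T. Creutzig, G. Dhillon, S. Nakatsuka, *The Kazhdan–Lusztig category of W-algebras of simply-laced Lie algebras at irrational levels*, arXiv:2603.04667.
- [CGR] T. Creutzig, A. Gainutdinov, I. Runkel, *A quasi-Hopf algebra for the triplet vertex operator algebra*, Commun. Contemp. Math. 22 (2020).
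- [CKM] T. Creutzig, S. Kanade, R. McRae, *Tensor categories for vertex operator superalgebra extensions*, Mem. Amer. Math. Soc. 295 (2024).
- [CLR1] T. Creutzig, S. Lentner, M. Rupert, *Characterizing braided tensor categories associated to logarithmic vertex operator algebras*, arXiv, 2021.
- [CLR2] T. Creutzig, S. Lentner, M. Rupert, *An algebraic theory for logarithmic Kazhdan–Lusztig correspondences*, arXiv:2306.11492.
- [DLM] C. Dong, H. Li, G. Mason, *Compact automorphism groups of vertex operator algebras*, IMRN 1996.
- [EGNO] P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, *Tensor Categories*, AMS, 2015.
- [FF] B. Feigin, D. Fuchs, *Representations of the Virasoro algebra*, in Representation of Lie Groups and Related Topics, 1990.
- [FGST] B. Feigin, A. Gainutdinov, A. Semikhatov, I. Tipunin, *Kazhdan–Lusztig correspondence for the representation category of the triplet W-algebra in logarithmic CFT*, Theor. Math. Phys. 148 (2006).
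- [FT] B. Feigin, I. Tipunin, *Logarithmic CFTs connected with simple Lie algebras*, arXiv:1002.5047.
- [FW] P. Forrester, S. O. Warnaar, *The importance of the Selberg integral*, Bull. Amer. Math. Soc. 45 (2008).
- [GLO] A. Gainutdinov, S. Lentner, T. Ohrmann, *Modularization of small quantum groups*, arXiv, 2018.
- [GN] T. Gannon, C. Negron, *Quantum SL(2) and logarithmic vertex operator algebras at (p,1)-central charge*, arXiv, 2021.
- [Hu] Y.-Z. Huang, *Cofiniteness conditions, projective covers and the logarithmic tensor product theory*, J. Pure Appl. Algebra 213 (2009).
- [LW] R. Laugwitz, C. Walton, *Constructing non-semisimple modular categories with relative monoidal centers*, IMRN 2022.
- [Le] S. Lentner, *A conditional algebraic proof of the logarithmic Kazhdan–Lusztig correspondence*, arXiv:2501.10735.
- [Li1] Haisheng Li, *Symmetric invariant bilinear forms on vertex operator algebras*, J. Pure Appl. Algebra 96 (1994).
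- [Li2] Haisheng Li, *The physics superselection principle in vertex operator algebra theory*, J. Algebra 196 (1997).
- [LS] Hao Li, S. Sugimoto, *A Lie algebraic pattern behind logarithmic CFTs*, arXiv:2409.07381.
- [Mc] R. McRae, *Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras*, arXiv:2611.17732.
- [NT] K. Nagatomo, A. Tsuchiya, *The triplet vertex operator algebra W(p) and the restricted quantum group at root of unity*, Adv. Stud. Pure Math. 61 (2011).
- [Ne] C. Negron, *Log-modular quantum groups at even roots of unity and the quantum Frobenius I*, Comm. Math. Phys. 382 (2021).
- [Sh] K. Shimizu, *Non-degeneracy conditions for braided finite tensor categories*, Adv. Math. 355 (2019).
- [SY1] K. Shimizu, H. Yadav, *Commutative exact algebras and modular tensor categories*, arXiv, 2024.
- [SY2] K. Shimizu, H. Yadav, *A Galois connection between subalgebras and tensor subcategories*, arXiv:2609.04073.
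- [Su1] S. Sugimoto, *On the Feigin–Tipunin conjecture*, arXiv:2004.05769.
- [Su2] S. Sugimoto, *Simplicity of higher rank triplet W-algebras*, arXiv:2105.00638.
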